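\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{shaf}[thm]{Shafarevich's Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{defs}[thm]{Definitions and Notation}
\newtheorem{num}[thm]{}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notn}[thm]{Notation}
\newtheorem{assume}[thm]{Assumption}
\numberwithin{equation}{thm}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\sO}{\mathscr O}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Ham}{Ham}

\title[Smooth families over simply connected bases]{Smooth families over simply
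connected bases: A topological analogue of Shafarevich's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a smooth projective family of $n$-folds with good minimal models,
over a projective manifold with finite fundamental group, is birationally
isotrivial if the fibers carry a non-zero holomorphic form of degree at least
$n-2$. The fibers need not be minimal, and no Torelli theorem is assumed. In
particular, this holds for all families of non-uniruled threefolds with
$\chi(\sO)\neq1$. The proof rests on a trace identity valid for every smooth
projective morphism to a simply connected projective manifold.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We work over $\C$. A \emph{family} is a smooth projective morphism $f:X\to B$ with
connected fibers between smooth connected varieties. It is \emph{birationally
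isotrivial} if its variation $\Var(f)$ is zero, that is, if it becomes birational
to a product after a generically finite base change.

The model for the study of such families is the following statement, proven by
Parshin and Arakelov.

\begin{shaf}
Let $B$ be a smooth curve and $q\geq2$.
\begin{enumerate}
\item The non-isotrivial families of curves of genus $q$ over $B$ are finite in
number.
\item There are none unless $B$ is hyperbolic.
\end{enumerate}
\end{shaf}

In higher dimensions one separates this into boundedness $(\mathbf B)$, rigidity
$(\mathbf R)$ and hyperbolicity $(\mathbf H)$. Rigidity fails. Kov\'acs and
Lieblich \cite{KL10} proved $(\mathbf B)$ for canonically polarized fibers.
Property $(\mathbf H)$ was established over curves by Migliorini, Kov\'acs and
Viehweg--Zuo \cite{Mig95,Kov96,VZ01}. Over higher dimensional bases it is due to
Campana--P\u aun \cite{CP19} and, for non-minimal fibers, to Popa--Schnell
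\cite{PS17}: the base of a family of maximal variation whose fibers have good
minimal models is of log general type.

For a curve, hyperbolicity is also a property of the fundamental group. In higher
dimensions this is no longer so, since there are simply connected projective
manifolds with ample cotangent bundle \cite{BD18}. The results just quoted say
nothing about families over them. L\"u, Sun and Zuo \cite{LSZ21} expect that bases
of non-trivial families nevertheless have large fundamental groups. The first test
of this expectation, stated in the generality of \cite{PS17}, is the following.

\begin{itemize}
\item[$(\mathbf T)$] {\sc (Topological Hyperbolicity, weak form)} \emph{If
$\pi_1(B)$ is finite, then every family over $B$ whose fibers have good minimal
models is birationally isotrivial.}
\end{itemize}

Over a simply connected base the period map is constant, so $(\mathbf T)$ holds
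whenever a Torelli theorem does. The difficulty is that Torelli theorems fail in
general. Our main result does without one.

\begin{thm}\label{T:main}
Let $f:X\to B$ be a family of relative dimension $n$, with $B$ projective and
$\pi_1(B)$ finite. Assume that a very general fiber $F$ has a good minimal model
(for instance, that it is of general type) and that
\[
H^0(F,\Omega_F^p)\neq0\quad\text{for some } p\geq n-2 .
\]
Then $f$ is birationally isotrivial.
\end{thm}

\begin{cor}\label{C:threefolds}
A family of non-uniruled threefolds with $\chi(\sO)\neq1$ over a projective manifold
with finite fundamental group is birationally isotrivial.
\end{cor}

The topology of $B$ enters through a second result, which makes no assumption on the
fibers. Let $B$ be simply connected. On the part of $X$ over a cycle $z\in H_2(B)$,
multiplication by $K=K_{X/B}$ is a first order deformation of multiplication by $K_F$.
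Its derivative is an endomorphism $G_K(z)$ of $H^*(F)$. The terminology is explained in
\S\ref{SS:terminology}.

\begin{thm}\label{T:trace}
Let $f:X\to B$ be any family over a simply connected projective manifold, and let
$\pi$ be the projector onto a quantum summand of $H^*(F)$. Then
\[
\Tr\bigl(\pi\,G_K(z)\bigr)=0\qquad\text{for all } z\in H_2(B,\Z).
\]
\end{thm}

To deduce \eqref{T:main} we take for $z$ the class of an ample curve, and for $\pi$ the
projector onto the summand generated by the holomorphic $(n-2)$-forms. The minimal
model program and the Hodge--Riemann relations show that the trace is positive when
$\Var(f)>0$.

The proof of \eqref{T:trace} uses Seidel's representation \cite{Sei97} and the quantum
product on a Hamiltonian fibration over $S^2$, as developed in \cite{LMP99,McD00}. Its
closest antecedent is McDuff's work \cite{McD10} on the descent of spectral
invariants. For monotone fibers that descent is equivalent to the vanishing of
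Polterovich's action--Maslov homomorphism, which measures $K^{n+1}$ on spheres. On the
algebraic side, the \emph{super}trace of $G_K$ on all of $H^*(F)$ is
$f_*(K\cdot c_n(T_{X/B}))$, and Riemann--Roch expresses this through Hodge bundles as
in \cite{BCOV94}. Because of the alternating signs, that formula does not give the
positivity we need. Theorem~\ref{T:trace} gives vanishing on each summand separately.

\begin{rem}
We do not prove $(\mathbf T)$ in full. The base is assumed to be projective, and fibers
whose holomorphic forms all have degree at most $n-3$ are not covered. See
\eqref{R:flips} for the point at which the bound on the degree is used.
\end{rem}

\begin{defs}
Cohomology has complex coefficients unless indicated otherwise, and divisors are
identified with their classes. A \emph{Hodge class} is a rational class of type
$(k,k)$ for some $k$. We write $\Lambda$ for the Novikov field of series
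$\sum a_iT^{r_i}$ with $a_i\in\C$ and real $r_i\to\infty$. It is algebraically closed.

For a closed symplectic manifold $(M,\omega)$, the small quantum product on
$H^*(M)\otimes\Lambda$ is defined by the three-point genus zero Gromov--Witten
invariants, the class $\beta$ having weight $T^{\omega\cdot\beta}$. We use its
associativity, the dimension formula and the divisor axiom \cite{FO99}. For projective
$M$ the invariants agree with the algebraic ones \cite{LT99}.
\end{defs}

\section{The trace of the relative canonical class}

In this section $f:X\to B$ is a family of relative dimension $n$ over a simply
connected projective manifold. We fix a fiber $F$ and a K\"ahler form $\omega$ on $X$,
and write $*$ for the quantum product of $(F,\omega|_F)$.

\subsection{Terminology}\label{SS:terminology}

\begin{num}\label{N:G}
By \cite{Del68} the restriction $H^*(X)\to H^*(F)$ is surjective. Choose a section $s$
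of it that respects the Hodge decompositions. Then $s$ identifies $H^*(X)$ with
$H^*(B)\otimes H^*(F)$ as an $H^*(B)$-module. Let $b_i$ be a basis of $H^2(B)$. Since
$H^1(B)=0$, for every $D\in H^2(X)$ there are degree preserving endomorphisms $G_i$ of
$H^*(F)$ with
\[
D\cdot s(a)\equiv s(D|_F\cdot a)+\sum b_i\cdot s(G_ia)\pmod{H^{\geq3}(B)\cdot H^*(X)}.
\]
For $z\in H_2(B,\Z)$ put $G_D(z)=\sum\langle b_i,z\rangle G_i$. This is linear in $D$
and in $z$.

Let $\Sigma\to B$ be a smooth map of class $z$ from a closed connected oriented
surface, and let $\eta\in H^2(X_\Sigma)$ be the class of a fiber. On $X_\Sigma$ we have
\begin{equation}\label{E:G}
D\cdot s(a)=s(D|_F\cdot a)+\eta\cdot s(G_D(z)a).
\end{equation}
For $a\in H^*(F)$ we abbreviate $\eta\cdot s(a)$ to $\eta a$. It does not depend on $s$.
\end{num}

\begin{defn}
A \emph{quantum summand} of $H^*(F)$ is the image of a degree preserving projector
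$\pi$ on $H^*(F)$ that commutes with quantum multiplication by every Hodge class.
\end{defn}

Taking constant terms in $T$ shows that such a $\pi$ also commutes with the cup product
by every Hodge class.

\begin{lem}\label{L:idempotents}
Every idempotent of $(H^{\rm even}(F)\otimes\Lambda,*)$ is a $\Lambda$-linear
combination of Hodge classes.
\end{lem}

\begin{proof}
The structure constants of $*$ are classes of algebraic cycles on $F^3$. Hence the Hodge
group of $H^*(F,\Q)$ acts by automorphisms of this finite dimensional commutative
algebra. The group is connected and there are finitely many idempotents, so it fixes
each of them. Its invariants are spanned by Hodge classes.
\end{proof}

\subsection{Fibrations over the sphere}

\begin{num}\label{N:seidel}
As $B$ is simply connected and $\omega$ is closed, the structure group of $f$ reduces
to $\Ham(F,\omega|_F)$ \cite[Theorem 6.36]{MS98}. By the Hurewicz theorem, a class
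$z\in H_2(B,\Z)$ is represented by a map $S^2\to B$. The pullback $P\to S^2$ of $f$ is a
Hamiltonian fibration. It has a symplectic form of class $\omega+k\eta$ for $k\gg0$, and
$c_1(P)=2\eta-K$.

There is a tame almost complex structure on $P$ for which the projection is
holomorphic. So only classes $\beta$ with $\eta\cdot\beta\geq0$ have non-zero
invariants. Give $\beta$ the weight $T^{\omega\cdot\beta}y^{\eta\cdot\beta}$, with $y$ a
formal variable, and write the quantum product of $P$ as
\[
a\circ b=a*_v b+y\,m(a,b)+O(y^2).
\]
The divisor axiom gives $a*_v\eta=a\cdot\eta$. We use the following results of Seidel
\cite{Sei97} and Lalonde--McDuff--Polterovich \cite{LMP99}, proven for arbitrary closed
fibers by McDuff \cite{McD00}.
\begin{enumerate}
\item $(a*_vb)|_F=a|_F*b|_F$.
\item The operator $a\mapsto m(\eta a,\eta)|_F$ on $H^*(F)\otimes\Lambda$ is quantum
multiplication by an invertible even element $S_z$.
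\item $S_{z+z'}=S_z*S_{z'}$ up to a factor in $\Lambda^\times$.
\end{enumerate}
We denote the operator in (2) by $S_z$ as well. Let $\mu$ be the operator that
multiplies $H^k(F)$ by $k/2$.
\end{num}

\begin{prop}\label{P:sphere}
Let $\pi$ be a degree preserving endomorphism of $H^*(F)$ that commutes with $K_F*$.
Then
\[
\Tr\bigl(\pi\,G_K(z)\bigr)=\Tr\bigl(\pi\,S_z^{-1}\mu\,S_z\bigr)-\Tr(\pi\mu).
\]
\end{prop}

\begin{proof}
Write $S=S_z$, let $\kappa$ be the operator $K_F*$, and put $\Phi(a)=m(a,\eta)|_F$ for
$a\in H^*(P)\otimes\Lambda$. Compare the coefficients of $y$ in
$(K\circ a)\circ\eta=K\circ(a\circ\eta)$ and restrict to $F$. Since $\eta|_F=0$, we get
\[
\Phi(K*_va)=\kappa\,\Phi(a)+m(K,\eta\cdot a)|_F .
\]
Let $S^\sigma$ be the contribution to the operator $S$ of a class $\sigma$ with
$\eta\cdot\sigma=1$. The space of three-pointed curves of class $\sigma$ has complex
virtual dimension $n+3-K\cdot\sigma$, so $S^\sigma$ raises degrees by $2K\cdot\sigma$.
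By the divisor axiom the last term above is
$\sum_\sigma(K\cdot\sigma)S^\sigma(a|_F)$. Therefore
\begin{equation}\label{E:Phi}
\Phi(K*_va)=\kappa\,\Phi(a)+[\mu,S](a|_F).
\end{equation}

By (\ref{N:seidel}.1) there is an endomorphism $\wh G$ of $H^*(F)\otimes\Lambda$ with
\[
K*_vs(a)=s(\kappa a)+\eta\,\wh Ga .
\]
Apply \eqref{E:Phi} to $s(a)$. This gives $\Phi s\kappa+S\wh G=\kappa\Phi s+[\mu,S]$. As
$S$ commutes with $\kappa$, it follows that
\[
\wh G=[\kappa,\,S^{-1}\Phi s]+S^{-1}\mu S-\mu .
\]
The commutator contributes nothing to $\Tr(\pi\wh G)$, because $\pi$ commutes with
$\kappa$.

It remains to compare $\wh G$ with $G_K(z)$. By \eqref{E:G}, the latter is the
contribution of $\beta=0$ to $\wh G$. The contribution of a class $\beta\neq0$ with
$\eta\cdot\beta=0$ raises degrees by $2K\cdot\beta$. If $K\cdot\beta\neq0$, its product
with $\pi$ is therefore traceless. If $K\cdot\beta=0$, it vanishes by the divisor axiom.
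Hence $\Tr(\pi\wh G)=\Tr(\pi G_K(z))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:trace}]
Write $S_z=(\sum\lambda_i\epsilon_i)*\exp(\nu)$, where $\lambda_i\in\Lambda^\times$, the
$\epsilon_i$ are orthogonal idempotents with sum $1$, and $\nu$ is nilpotent. By
\eqref{L:idempotents}, $\pi$ commutes with each $\epsilon_i$, and hence with
$\sum\lambda_i\epsilon_i$. Apply \eqref{P:sphere} to $kz$ and use (\ref{N:seidel}.3). The
semisimple factors cancel in the trace, and we obtain
\[
k\Tr\bigl(\pi G_K(z)\bigr)=\Tr\bigl(\pi\,e^{-k\nu}\mu\,e^{k\nu}\bigr)-\Tr(\pi\mu)
\qquad\text{for all }k\geq1 .
\]
Both sides are polynomials in $k$. The linear coefficient on the right is
$\Tr(\pi[\mu,\nu])=\Tr([\pi,\mu]\nu)$. This is zero because $\pi$ preserves degrees.
\end{proof}

\section{Holomorphic forms and the minimal model program}

\begin{assume}\label{A:setup}
In this section $f:X\to B$ is a family of relative dimension $n\geq2$ over a simply
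connected projective manifold of positive dimension. A very general fiber has a good
minimal model, and $H^0(F,\Omega_F^{n-2})\neq0$.
\end{assume}

On a projective manifold $W$ we use the sesquilinear pairing
\[
h_W(a,b)=(\sqrt{-1})^{(n-2)^2}\int_Wa\cdot\bar b .
\]
If $\Omega$ is a holomorphic $(n-2)$-form, then $h_W(D_1\cdots D_r\Omega,\Omega)\geq0$
whenever the $D_i$ are nef divisors. The same holds if $r=1$ and $D_1$ is effective. The
inequality is strict if $\Omega\neq0$, $r=\dim W-n+2$, and the $D_i$ are semi-ample and
big.

\subsection{The summand generated by forms}

Put $V^k=H^{n-2+k,k}(F)$ for $k=0,1,2$, and
\[
M=V^0\ \oplus\ \NS(F)\cdot V^0\ \oplus\ V^2\ \subseteq\ V=V^0\oplus V^1\oplus V^2 .
\]
The form $h_F$ is Hermitian and non-degenerate on $V$. If $L$ is ample, then
$V^2=L^2V^0$. By the Hodge--Riemann relations, $h_F$ is positive definite on $LV^0$ and
negative definite on its orthogonal complement in $V^1$.

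\begin{lem}\label{L:forms}
If $\Omega$ is a holomorphic form on $F$, then $\Omega*a=\Omega\cdot a$ for all $a$.
\end{lem}

\begin{proof}
Let $\beta\neq0$. The virtual class of $\overline M_{0,3}(F,\beta)$ is the pullback to
the universal curve of the virtual class of $\overline M_{0,2}(F,\beta)$. The latter is a
rational combination of classes of projective manifolds $U$ mapping to
$\overline M_{0,2}(F,\beta)$. After a generically finite cover of $U$, every component
of the universal curve over $U$ is birational to $U\times\PP^1$. On a resolution of such
a component, $\Omega$ is pulled back from $U$. So are the other two insertions. The
integral over the component is thus zero, and $\langle\Omega,a,b\rangle_\beta=0$.
\end{proof}

\begin{prop}\label{P:summand}
The form $h_F$ is non-degenerate on $M$, and the $h_F$-orthogonal projector
$\pi:H^*(F)\to M$ makes $M$ a quantum summand.
\end{prop}

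\begin{proof}
The orthogonal complement of $M$ in $V$ lies in $V^1$ and is orthogonal to $LV^0$. So it
is negative definite, which proves the first claim.

The Hodge classes span a subalgebra $A$ of the quantum cohomology. By \eqref{L:forms} and
the Lefschetz $(1,1)$ theorem, $A*V^0=A\cdot V^0=M\otimes\Lambda$. Hence this space is an
$A$-module. For a Hodge class $a$, each coefficient of the series $a*$ therefore
preserves $M$. These coefficients are real operators, self-adjoint for the intersection
form. So they preserve the orthogonal complement of $M$ as well.
\end{proof}

\subsection{Null sets}

\begin{num}\label{N:mmp}
By \cite[Theorem 2.12 and Corollary 2.9]{HX13}, a minimal model program over $B$
\[
X=X_0\dashrightarrow X_1\dashrightarrow\cdots\dashrightarrow X_r=X'
\]
ends with $K_{X'}$ semi-ample over $B$. The $X_j$ are $\Q$-factorial and terminal. Let
$X_j\to Z_j$ be the contraction at the $j$-th step, and let $p:\wt X\to X$ and
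$q_j:\wt X\to X_j$ be a common resolution. The \emph{transform} of a $\Q$-divisor $D$ on
$X_j$ is the $\Q$-divisor $\wh D=p_*q_j^*D$ on $X$.

Let $C\subseteq B$ be a general complete intersection curve of very ample divisors. Write
$Y$, $Y_j$, $Y'$, $\wt Y$ for the restrictions of $X$, $X_j$, $X'$, $\wt X$ to $C$. These
have dimension $n+1$. We take for $F$ a general fiber of $Y\to C$.

Let $R\subseteq H^*(Y)$ be the image of $H^*(X)$. By \eqref{N:G}, the kernel of
$R\to H^*(F)$ is $\eta H^*(F)$. In particular, the part of $R$ of type $(n-2,0)$ maps
isomorphically to $V^0$. We use this to regard the elements of $V^0$ as holomorphic forms
on $Y$.
\end{num}

These forms induce reflexive forms on the $Y_j$ and on the $Z_j\times_BC$. Each of these
varieties is klt for a suitable boundary. For morphisms between such varieties, Kebekus
\cite[Theorem 5.2]{Keb13} constructs a functorial pullback of reflexive forms which
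extends the usual one. So the following definition makes sense on all of them and on
$\wt Y$.

\begin{defn}
A closed subset is \emph{null} if every $\Omega\in V^0$ pulls back to zero on a
resolution of each of its components.
\end{defn}

Closed subsets of dimension less than $n-2$ are null. Pullback of forms by a dominant
morphism of smooth varieties is injective. Together with functoriality, this shows that
closed subsets of null sets are null. It also shows that images and preimages of null sets
under the morphisms between our models are null. If a cycle on $Y$ or $\wt Y$ has null
support, then the product of its class with any $\Omega\in V^0$ is zero.

\begin{prop}\label{P:mmp}
Outside null sets, every $Y_j$ is smooth, and $Y_j\dashrightarrow Y_{j+1}$ is either an
isomorphism or the blowing up of a smooth subvariety of codimension two of $Y_{j+1}$.
\end{prop}

\begin{proof}
Assume the statement for the steps before the $j$-th. Then $Y\dashrightarrow Y_j$ is a
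morphism outside a null set. Hence for every $\Q$-divisor $D$ on $X_j$,
\begin{equation}\label{E:transform}
(p^*\wh D-q_j^*D)|_{\wt Y}\ \text{ has null support.}
\end{equation}

Let $\varphi:Y_j\to Z=Z_j\times_BC$ be the contraction. We claim that the locus in $Z$
over which $\varphi$ has fibers of dimension at least two is null. This locus has
dimension at most $n-2$. Suppose that it has a component $W$ on which some
$\Omega\in V^0$ is non-zero. Then $\dim W=n-2$, and $\varphi$ contracts a divisor onto
$W$. As $C$ is general, $X_j\to Z_j$ is divisorial, and the image of its exceptional
divisor $E$ has codimension three.

On each component of $q_j^*E|_{\wt Y}$, the form $\Omega$ is pulled back from a variety of
dimension at most $n-2$. The divisor $-q_j^*E$ is nef on the fibers over this variety. It
is big on the general such fiber for the strict transform of a divisor contracted onto
$W$. Using \eqref{E:transform} we find
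\[
h_Y(\wh E^3\Omega,\Omega)=h_{\wt Y}\bigl(q_j^*E\cdot(-q_j^*E)^2\,\Omega,\Omega\bigr)>0 .
\]
On the other hand, the image of $E$ meets a general fiber of $Z_j\to B$ in dimension at
most $n-3$. So $\Omega$ vanishes on the part of $q_j^*E$ in a general fiber. Pushing
forward by $p$ gives $(\wh E\,\Omega)|_F=0$. Since $\wh E\,\Omega\in R$, this class lies in
$\eta H^*(F)$, and so does its conjugate. As $\eta^2=0$, we get
$\wh E^2\,\Omega\,\overline\Omega=0$. This contradiction proves the claim.

Thus, after removing a null set from $Z$, the source of $\varphi$ is smooth, its fibers
have dimension at most one, and $-K_{Y_j}$ is $\varphi$-ample. By the theorem of Ando and
Wi\'sniewski \cite{And85}, \cite[Theorem 1.2]{Wis91}, such a birational contraction is the
blowing up of a smooth variety along a smooth, possibly empty, subvariety of codimension
two. If $\varphi$ is small, this subvariety is empty, and the flip is an isomorphism
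outside a null set.
\end{proof}

\subsection{Intersection numbers}

\begin{notn}
Let $J$ be the set of $j$ such that the $j$-th step is divisorial and its exceptional
divisor $E_j$ restricts to a divisor on $Y_j$ which is not null. For $j\in J$ put
$e_j=\wh E_j$. From now on we use the same letter for a $\Q$-divisor on $X'$ and for its
transform, and we put $N=K_{X'/B}$. Note that $\eta$ is the restriction of such a divisor.
By \eqref{P:mmp},
\begin{equation}\label{E:K}
K\cdot\Omega=\Bigl(N+\sum_{j\in J}e_j\Bigr)\cdot\Omega\quad\text{in $R$, for all }
\Omega\in V^0 .
\end{equation}
By \eqref{E:transform}, a product of transforms with a form in $V^0$ may be computed on
$\wt Y$ using the pullbacks by the $q_j$.
\end{notn}

\begin{lem}\label{L:numbers}
Let $j\in J$ and $\Omega,\Omega'\in V^0$.
\begin{enumerate}
\item If $D_1,D_2$ are transforms of divisors on models $X_k$ with $k>j$, then
$h_Y(e_jD_1D_2\Omega,\Omega')=0$.
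\item If $h_F(e_j\Omega,e_j\Omega)\neq0$, then $h_Y(Ke_j\Omega,e_j\Omega)\leq0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By \eqref{P:mmp} we may assume that $D_1$ and $D_2$ come from $X_{j+1}$. On each
component of $q_j^*E_j|_{\wt Y}$, the class $D_1D_2\Omega\overline{\Omega'}$ has degree
$2n$ and is pulled back from a variety of dimension at most $n-1$. So its integral
vanishes.

(2) The hypothesis implies that $E_j$ dominates $B$. By Bertini's theorem $E_j|_{Y_j}$ is
then irreducible. Choose resolutions $\wt E$ of this divisor and $\Gamma$ of its image in
$Y_{j+1}$, with a morphism $\rho:\wt E\to\Gamma$. By (1), applied to the indices smaller
than $j$, we may replace $K$ by the transform of $K_{Y_j/C}$. The argument for (1) also
shows that the $q_j$-exceptional components of $q_j^*E_j$ contribute nothing. Hence
\[
h_Y(Ke_j\Omega,e_j\Omega)=h_\Gamma\bigl(\rho_*(E_j\cdot K_{Y_j/C})\,\Omega,\Omega\bigr),
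\qquad h_F(e_j\Omega,e_j\Omega)=-h_\Gamma(\eta\,\Omega,\Omega).
\]
Outside a null set, $\rho$ is the projectivization of the rank two normal bundle
$\mathscr N$ of the center. There $\rho_*E_j=-1$ and $\rho_*E_j^2=-c_1(\mathscr N)$, so
\[
\rho_*(E_j\cdot K_{Y_j/C})=-K_{Y_{j+1}/C}-c_1(\mathscr N)=-K_{\Gamma/C}.
\]
Divisors with null support do not affect the pairing. It follows that
$h_Y(Ke_j\Omega,e_j\Omega)=-h_\Gamma(K_{\Gamma/C}\,\Omega,\Omega)$. By hypothesis, $\Omega$
is a non-zero form of top degree on the general fiber of $\Gamma\to C$. It therefore
defines a non-zero section of $\omega_{\Gamma/C}$. So $K_{\Gamma/C}$ is effective, and the
inequality follows.
\end{proof}

\section{Proof of the main theorem}

\subsection{Positivity of the trace}

We keep the assumptions and notation of the previous section. For $D\in\NS(X)_\Q$ put
\[
t(D)=\Tr\bigl(\pi\,G_D([C])\bigr),
\]
with $\pi$ as in \eqref{P:summand}.

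\begin{lem}\label{L:lifts}
Let $m_i$ and $m_i^\vee$ be homogeneous elements of $R$ whose restrictions to $F$ are bases
of $M$. Assume that $h_F(m_i,m_k^\vee)=\delta_{ik}$ and $h_Y(m_i,m_k^\vee)=0$ for all
$i,k$. Then
\[
t(D)=\sum_ih_Y(Dm_i,m_i^\vee).
\]
\end{lem}

\begin{proof}
There is an endomorphism $u$ of $H^*(F)$ such that $s'=s+\eta u$ sends $m_i|_F$ to $m_i$.
By \eqref{E:G} we have $D\cdot s'(a)=s'(D|_F\cdot a)+\eta\,G'a$, where
$G'=G_D([C])+[D|_F,u]$. Since $\pi$ commutes with $D|_F$, we have $t(D)=\Tr(\pi G')$. The
class $s'(D|_F\cdot m_i|_F)$ is a combination of the $m_k$, so it is $h_Y$-orthogonal to
$m_i^\vee$. Hence $h_Y(Dm_i,m_i^\vee)=h_F(G'm_i,m_i^\vee)$. These numbers sum to
$\Tr(\pi G')$.
\end{proof}

\begin{prop}\label{P:positive}
If $N-\varepsilon\eta$ is nef on $Y'$ for some rational $\varepsilon>0$, then $t(K)>0$.
\end{prop}

\begin{proof}
Let $H$ be a $\Q$-divisor on $X'$ that is ample on $Y'$. We first construct a basis of $M$
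adapted to $H$.

The form $h_F$ is positive definite on $HV^0$, and this subspace of $V^1$ has dimension
$\dim V^0$. So $h_F$ is negative definite on its orthogonal complement in $V^1$, and
$H^2V^0=V^2$. Let $\mathfrak n\subseteq R$ be the span of the classes $D\Omega$, with $D$
a divisor on $X'$ and $\Omega\in V^0$.

The map $\NS(X)_\Q\to\NS(F)_\Q$ is surjective, by \eqref{N:G} and the semisimplicity of
polarized Hodge structures. Its source is spanned by the transforms of the divisors on $X'$
and of the exceptional divisors of \eqref{N:mmp}. Hence
\[
\NS(F)\cdot V^0=\mathfrak n|_F+\sum_{j\in J}(e_jV^0)|_F .
\]
By (\ref{L:numbers}.1) with $D_2=\eta$, these summands are mutually orthogonal. We
therefore obtain a basis of $M$ by restricting the following elements of $R$.
\begin{enumerate}
\item[(a)] The classes $\Omega_a$, $H\Omega_a$, $H^2\Omega_a$, where the $\Omega_a$ form a
basis of $V^0$ with $h_F(H^2\Omega_a,\Omega_b)=\delta_{ab}$.
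\item[(b)] Classes $v_b\in\mathfrak n$ with $h_F(v_b,v_c)=-\delta_{bc}$, whose restrictions
span the orthogonal complement of $HV^0$ in $\mathfrak n|_F$. The class $H^2v_b$ has type
$(n+1,3)$, so it lies in $\eta V^2=\eta H^2V^0$. After adding an element of $\eta V^0$ to
$v_b$, we may assume that $H^2v_b=0$.
\item[(c)] Classes $u_c$, each of the form $e_j\Omega$, with $h_F(u_c,u_d)=-\delta_{cd}$,
whose restrictions span $\sum(e_jV^0)|_F$. We choose these independently of $H$.
\end{enumerate}
Put $\Omega_a'=\sum_bh_Y(H^3\Omega_a,\Omega_b)\,\Omega_b$. Using (\ref{L:numbers}.1), one
checks that the hypotheses of \eqref{L:lifts} hold with the following dual elements:
\[
\begin{array}{c|ccccc}
m&\Omega_a&H\Omega_a&H^2\Omega_a&v_b&u_c\\ \hline
m^\vee&H^2\Omega_a-\eta H\Omega_a'&H\Omega_a-\eta\Omega_a'&\Omega_a&-v_b&-u_c
\end{array}
\]
Write $t=t'+t''$, where $t'$ is the contribution of (a) and (b), and $t''$ is that of (c).
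The linear function $t''$ does not depend on $H$, and so neither does $t'$.

By (\ref{L:numbers}.2) we have $t''(K)\geq0$. By (\ref{L:numbers}.1) we have $t'(e_j)=0$,
so \eqref{E:K} gives $t'(K)=t'(N)$. Moreover, $t'(\eta)$ is the number of elements in (a)
and (b), which is positive. It is thus enough to prove that $t'(N-\varepsilon\eta)\geq0$.
Since $N-\varepsilon\eta$ is a limit of divisors $H$ as above, we need only show that
$t'(H)\geq0$. In the basis adapted to $H$,
\[
t'(H)=\sum_ah_Y(H^3\Omega_a,\Omega_a)-\sum_bh_Y(Hv_b,v_b).
\]
The first sum is positive.

For the second sum we pass to $\wt Y$, where the pullback of $H$ from $Y'$ is semi-ample and
big. If $L$ is ample on $\wt Y$, then by the Hodge--Riemann relations the form
$h_{\wt Y}(L\,\cdot\,,\cdot)$ on $H^{n-1,1}(\wt Y)$ has exactly $h^{n-2,0}(\wt Y)$ positive
eigenvalues. In the limit, $h_{\wt Y}(H\,\cdot\,,\cdot)$ has at most that many. It is
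positive definite on $H\cdot H^{n-2,0}(\wt Y)$, which has dimension $h^{n-2,0}(\wt Y)$. So
it is negative semi-definite on the orthogonal complement of this subspace. The class $v_b$
lies in that complement because $H^2v_b=0$. Hence $h_Y(Hv_b,v_b)\leq0$, and $t'(H)\geq0$.
\end{proof}

\subsection{The main theorem}

\begin{proof}[Proof of Theorem \ref{T:main}]
Replacing $B$ by its universal cover, we may assume that it is simply connected. Suppose
that $\Var(f)>0$. By Kawamata's theorem \cite[Theorem 1.1]{Kaw85}, the Iitaka dimension of
$\det f_*\omega_{X/B}^m$ is at least $\Var(f)$ for some $m>0$. This line bundle therefore
has positive degree on complete intersection curves of very ample divisors.

Replace $X$ by its product with an abelian variety of dimension $p+2-n$. This does not
change the sheaves $f_*\omega_{X/B}^m$, and it puts us in the situation of
\eqref{A:setup}. Choose $C$ as in \eqref{N:mmp} and let $g:Y\to C$ be the restricted
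family. Then $\deg g_*\omega_{Y/C}^m>0$. By \cite[Theorem 3.5]{Vie83} it follows that
$g_*\omega_{Y/C}^k$ is ample for all sufficiently divisible $k$. For such $k$, its pullback
to $Y'$ surjects onto $\sO_{Y'}(kN)$, since $N$ is semi-ample over $C$. Hence
$N-\varepsilon\eta$ is nef on $Y'$ for small $\varepsilon>0$.

Now \eqref{P:positive} gives $t(K)>0$, whereas \eqref{T:trace} and \eqref{P:summand} give
$t(K)=0$.
\end{proof}

\begin{rem}\label{R:flips}
Theorem~\ref{T:trace} and \eqref{L:forms} involve no restriction on the degree of the forms.
The bound $n-2$ is needed in \eqref{P:mmp}, where it makes all flipping loci null. A form of
lower degree may be non-zero on a flipping locus, and we do not know the sign of the
resulting contribution to $t(K)$.
\end{rem}

\section{Applications}

\begin{proof}[Proof of Corollary \ref{C:threefolds}]
Non-uniruled threefolds have good minimal models \cite{Kol92}. If $\chi(\sO_F)\neq1$, then
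$H^0(F,\Omega^p_F)\neq0$ for some $p\geq1$. So \eqref{T:main} applies.
\end{proof}

\begin{cor}\label{C:general type}
Let $f:X\to B$ be a family of $n$-folds of general type over a projective manifold, with
$\Var(f)>0$. Then $\pi_1(B)$ is infinite in each of the following cases.
\begin{enumerate}
\item The fibers have Albanese dimension at least $n-2$.
\item Some fiber has a dominant rational map to a projective manifold of dimension at least
$n-2$ with positive geometric genus.
\item $n=4$ and $\chi(\sO_F)\neq1-h^1(\sO_F)$.
\end{enumerate}
\end{cor}

\begin{proof}
The fibers have good minimal models by \cite{BCHM10}, and their Hodge numbers are constant.
In each case there is a non-zero holomorphic form of degree at least $n-2$.
\end{proof}

\begin{cor}
In the situation of \eqref{T:main}, assume that $B$ is simply connected and $F$ is of
general type. Then $X$ is birational to $F\times B$ over $B$.
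\end{cor}

\begin{proof}
By the invariance of plurigenera \cite{Siu98}, the fibers of the relative canonical model
are the canonical models of the fibers. They define a morphism from $B$ to the separated
Deligne--Mumford stack of stable varieties \cite{Kol23}. By \eqref{T:main} the induced map
to the coarse moduli space is constant. So the relative canonical model is a fiber bundle
with finite structure group. It is trivial because $B$ is simply connected.
\end{proof}

\end{document}
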